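\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{defi}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\fix}{fix}

\title[Random Schreier graphs with two generators]{Random Schreier Graphs of Classical Groups with Two Generators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that two random elements of a classical group of large dimension over $\F_q$ generate an expander on every orbit of $r$-tuples of vectors, for each fixed $q$ and $r$. Eberhard and Jezernik obtained expansion from $q^{Cr^3}$ random elements, and two is the least possible number. Only one of the two elements needs to be random. The other may be any element whose eigenspaces are small. The main step is an estimate for the expected number of fixed points of a word in one random and one fixed matrix.
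\end{abstract}
\maketitle

\section*{Introduction}

We study the Schreier graphs of a finite classical group acting on $r$-tuples of vectors in its natural module $V=\F_q^n$. Two elements $a$ and $b$ of the group make each orbit into a $4$-regular graph, with normalized adjacency operator
$$T=\tfrac14\,(a+a^{-1}+b+b^{-1}).$$
Let $q$ and $r$ be fixed, let $n\to\infty$, and choose $a$ and $b$ independently and uniformly. We prove that, apart from an event of exponentially small probability, every nontrivial eigenvalue $\lambda$ of $T$ on every orbit satisfies
$$|\lambda|\leq 1-K^{-2},\qquad\text{where}\quad K=40\,q^{10^4r^3}.$$
This holds for the linear, symplectic, unitary and orthogonal groups (Corollary~\ref{cor:main}).

For the symmetric group, the corresponding theorem is due to Broder and Shamir \cite{BS} when $r=1$, and to Friedman, Joux, Roichman, Stern and Tillich \cite{FJRST} for every fixed $r$. For groups of Lie type of bounded rank, a random pair even generates an expanding Cayley graph, by Bourgain and Gamburd \cite{BG} and Breuillard, Green, Guralnick and Tao \cite{BGGT}, but the gap obtained there depends on the rank. In large rank, Eberhard and Jezernik \cite{EJ} proved that $k$ random elements generate expanders on the orbits of $r$-tuples provided that $k\geq q^{Cr^3}$. This was a main ingredient of their work on Babai's conjecture. To our knowledge, it remained open whether two generators suffice, or indeed any number independent of $q$ and $r$.

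Our proof uses no randomness in $a$. Theorem~\ref{thm:main} applies to every $a$ whose eigenspaces, over the algebraic closure, have dimension at most $n/K$. For instance, $a$ can be a Singer cycle or a single unipotent Jordan block.

Like \cite{BS,FJRST,EJ}, we use the trace method. Its limitation for matrices is that a random matrix is determined by its values on $n$ independent vectors. One can therefore follow a tuple only along words of length $O(n)$, and on two letters there are too few of these to outweigh the $q^{rn}$ possible starting points. Here only the occurrences of $b$ are limited, and between them we insert large powers of $a$. The letter $a$ is then used many more than $n$ times, so it has to be treated algebraically. We write the expected number of fixed points as a sum over subspaces and attach to each subspace an integer, its \emph{defect}, by replacing $a$ with an indeterminate $t$. Specializing $t$ to $0$, $1$ and $\infty$ shows that subspaces of small defect are rare.

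Several ingredients have earlier counterparts. Sums over linear dependencies in a trajectory, and the special role of proper powers, appear for words in independent random matrices in \cite{EJ} and in the work of Ernst-West, Puder and Seidel \cite{EPS}. Products of one generator with many powers of the other were used to study random generation in \cite{EV}. The passage to reduced words in Lemma~\ref{lem:ihara} is a form of the standard Ihara--Bass argument, as used for example in \cite{BC}.

Our gap depends on $q$ and $r$, whereas the gap in \cite{EJ}, with more generators, does not. We do not prove that the graphs are nearly Ramanujan, and we make no claim about Cayley graphs.

\section{Classical Groups and Frames}

This section fixes notation that covers the four families of groups at once, and records two standard estimates.

\subsection{Forms}
Let $\F=\F_q$ and $V=\F^n$. We assume that $V$ carries one of the following structures:
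\begin{enumerate}
\item[(L)] no form;
\item[(S)] a nondegenerate alternating form $\langle\,,\rangle$;
\item[(U)] a nondegenerate hermitian form $\langle\,,\rangle$, where $q$ is a square;
\item[(O)] a quadratic form whose polar form $\langle\,,\rangle$ is nondegenerate.
\end{enumerate}
Forms are linear in the first variable. A bar denotes the involution of $\F$ in case (U) and the identity otherwise. Let $G$ be the full isometry group of $V$, and let $G_0$ be $SL(V)$, $Sp(V)$, $SU(V)$ or $\Omega(V)$, respectively. A \emph{random element} will always mean a uniformly distributed element of a fixed coset of $G_0$ in $G$.

Let $\cF_m$ be the additive group of forms on $\F^m$ of the same kind as the form on $V$, degenerate ones included. In case (L) we put $\cF_m=0$. In the other cases
$$|\cF_m|=q^{\binom m2}|\cF_1|^m,\qquad\text{with}\quad |\cF_1|=1,\ \sqrt q,\ q,\quad\text{respectively}.$$
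Thus $|\cF_m|\leq q^{m^2}$ in all cases. For $u=(u_1,\dots,u_m)\in V^m$, let $\gamma(u)\in\cF_m$ be the pullback of the form on $V$ along the map $e_k\mapsto u_k$.

\subsection{Characters}\label{sec:char}
Suppose that we are not in case (L). There is a surjective additive map $\tau$ from the $m\times m$ matrices onto $\cF_m$. It sends $Z$ to $Z-Z^{\mathsf T}$ in case (S), to $Z+\bar Z^{\mathsf T}$ in case (U), and to the quadratic form $z\mapsto z^{\mathsf T}Zz$ in case (O). In each case
$$\gamma(u+u')-\gamma(u)-\gamma(u')=\tau\big((\langle u_k,u'_l\rangle)_{k,l}\big).$$
Fix a nontrivial additive character $\psi$ of $\F$. For each character $\xi$ of $\cF_m$ there is a unique matrix $\Xi$ with $\xi(\tau(Z))=\psi(\sum_{k,l}\Xi_{kl}Z_{kl})$ for all $Z$. We call it the \emph{matrix of $\xi$}. It determines $\xi$, because $\tau$ is onto. Put
$$\beta_\xi(u,u')=\sum_{k,l}\Xi_{kl}\langle u_k,u'_l\rangle .$$

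\begin{lemma}\label{lem:bias}
Let $U$ be a subspace of $V^m$ on which $\beta_\xi$ has rank $\rho$, and let $u^0\in V^m$. Then
$$\big|\EE_{u\in u^0+U}\ \xi(\gamma(u))\big|\leq q^{-\rho/2}.$$
\end{lemma}

\begin{proof}
With $u$ uniform in $u^0+U$ and $u'$ uniform in $U$, the square of the left side is
$$\EE_{u,u'}\ \xi\big(\gamma(u+u')-\gamma(u)\big)=\EE_{u'}\ \xi(\gamma(u'))\ \EE_u\ \psi(\beta_\xi(u,u')).$$
The inner average vanishes unless $\beta_\xi(\cdot,u')$ is zero on $U$. This happens with probability $q^{-\rho}$.
\end{proof}

\subsection{Frames}
An \emph{$m$-frame} is a linearly independent $m$-t uple of vectors of $V$. The following count is carried out in Appendix~\ref{app}.

\begin{lemma}\label{lem:frames}
Let $1\leq m\leq n/100$ and $f\in\cF_m$. The $m$-frames $u$ with $\gamma(u)=f$ form a single orbit, both of $G$ and of $G_0$, and there are at least $(1-q^{-n/3})\,q^{mn}/|\cF_m|$ of them.
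\end{lemma}

In particular, if $b$ is a random element, $u$ is an $m$-frame and $u'\in V^m$, then
\begin{equation}\label{eq:prob}
\PP(bu=u')\leq\frac{|\cF_m|\,q^{-mn}}{1-q^{-n/3}}\ \mathbf 1\big[\gamma(u)=\gamma(u')\big].
\end{equation}
Let $X_r$ be the set of $r$-frames, where $r\leq n/100$. It consists of exactly $\omega=|\cF_r|$ orbits. For $g\in G$, we write $\fix(g)$ for the number of elements of $X_r$ fixed by $g$.

\section{The Defect of a Subspace}\label{sec:defect}

There is no randomness in this section. We fix $a\in GL(V)$ and let $\mu=\mu(a)$ be the number of its invariant factors, so that $V$ is a direct sum of $\mu$ cyclic $\F[a]$-modules. Equivalently, $\mu$ is the largest dimension of an eigenspace of $a$ over the algebraic closure of $\F$.

\subsection{Polynomial matrices}
If $M(t)$ is a matrix over $\F[t]$, we write $M(a)$ for the block matrix obtained by substituting $a$ for $t$.

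\begin{lemma}\label{lem:smith}
If the entries of $M(t)$ have degree at most $d$, and $M(t)$ has rank $\rho$ over $\F(t)$, then $\rank M(a)\geq\rho\,(n-\mu d)$.
\end{lemma}

\begin{proof}
Passing to a submatrix, we may assume that $M(t)$ is a nonsingular $\rho\times\rho$ matrix. Let $f_1,\dots,f_\rho$ be the diagonal entries of its Smith normal form. Their degrees add up to $\deg\det M(t)\leq\rho d$. On each cyclic summand of $V$, the kernel of $f_k(a)$ has dimension at most $\deg f_k$. Hence $\dim\ker M(a)=\sum_k\dim\ker f_k(a)\leq\mu\rho d$.
\end{proof}

\subsection{Subspaces on a cycle}
Let $(j_p)$ be a sequence of nonzero integers indexed by the \emph{positions} $p\in\Z/2N\Z$. We call it \emph{aperiodic} if it is not invariant under any rotation $p\mapsto p+2k$ other than the identity. For the rest of this section we assume that
\begin{equation}\label{eq:hyp}
(j_p)\text{ is aperiodic},\qquad 0<|j_p|\leq d\ \text{ for all }p,\qquad \mu d\leq n/4.
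\end{equation}

For $s\geq1$, let $E_s=(\F^s)^{\Z/2N\Z}$. An element of $E_s\otimes V$ is a sequence $v=(v_p)$ of $s$-tuples of vectors. For a subspace $\Lambda\subseteq E_s$ and $i\in\{0,1\}$, define
\begin{align*}
U_i(\Lambda)&=\{v\in\Lambda\otimes V\mid v_{p+1}=a^{j_p}v_p\ \text{ for all }p\equiv i \bmod 2\},\\
\Delta_i(\Lambda)&=\tfrac n2\dim\Lambda-\dim U_i(\Lambda).
\end{align*}
We say that $\Lambda$ is \emph{constant} if $\Lambda=S^{\Z/2N\Z}$ for a subspace $S\subseteq\F^s$. In that case $U_i(\Lambda)\cong(S\otimes V)^N$, and so $\Delta_0(\Lambda)=\Delta_1(\Lambda)=0$.

Let $\iota_i$ be the involution that exchanges the positions $p$ and $p+1$ for every $p\equiv i\bmod 2$. It acts on $E_s$ by permuting the blocks. For such $p$, put
$$\lambda_i(p)=j_p\qquad\text{and}\qquad\lambda_i(p+1)=-j_p.$$
The equations defining $U_i$ then read $v_{\iota_ip}=a^{\lambda_i(p)}v_p$ for all $p$. Let $\Pi_{i,j}$ be the coordinate projection of $E_s$ onto the blocks with $\lambda_i(p)=j$.

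Fix $i$, and let $F\subseteq E_s$ be the sum of the blocks with $\lambda_i(p)>0$. Since $E_s=F\oplus\iota_iF$, we may identify $E_s$ with $F\oplus F$ in such a way that $\iota_i$ exchanges the two summands. Let $\Theta(t)$ be the diagonal matrix on $F$ that multiplies block $p$ by $t^{\lambda_i(p)}$, and let $\Phi(t)$ be the polynomial matrix from $\Lambda$ to $F$ given by
$$\Phi(t)(z,z')=z'-\Theta(t)z.$$
Then $U_i(\Lambda)=\ker\Phi(a)$.

\begin{defi}
Let $\kappa$ be the dimension of the kernel of $\Phi(t)$ over $\F(t)$. The $i$th \emph{defect} of $\Lambda$ is the integer $\sigma_i(\Lambda)=\dim\Lambda-2\kappa$.
\end{defi}

\begin{example}
Let $s=1$, and let $\Lambda$ be the hyperplane $z_p=z_{p'}$, where $p\neq p'$. This is a nontrivial condition on the graph of $\Theta(t)$, so $\kappa=N-1$ and both defects equal $1$. In Section~\ref{sec:words}, this subspace accounts for a trajectory that uses one edge labeled $b$ twice.
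\end{example}

\begin{lemma}\label{lem:defect}
The defect $\sigma=\sigma_i(\Lambda)$ is nonnegative and has the following properties.
\begin{enumerate}[\quad(a)]
\item $\Delta_i(\Lambda)\geq n\sigma/4$.
\item $\Lambda$ contains an $\iota_i$-invariant subspace of codimension at most $3\sigma$.
\item If $\sigma=0$, then $\Lambda$ is invariant under $\iota_i$ and under every $\Pi_{i,j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Lambda_0$, $\Lambda_1$ and $\Lambda_\infty$ be the subspaces of $\Lambda$ cut out by $z'=0$, by $z'=z$ and by $z=0$. The first two are the kernels of $\Phi(0)$ and $\Phi(1)$. The third is the kernel at $t^{-1}=0$ of $\Theta(t)^{-1}\Phi(t)$, which is a polynomial matrix in $t^{-1}$. Specialization cannot increase rank, so each of the three has dimension at least $\kappa$. Since $\Lambda_0\cap\Lambda_\infty=0$, we get $\sigma\geq0$.

(a) On $\Lambda_\infty$, the map $\Phi(t)$ is injective and independent of $t$. So in suitable bases over $\F$ we have
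$$\Phi(t)=\begin{pmatrix}I&*\\0&M(t)\end{pmatrix},$$
where the identity block has size $\dim\Lambda_\infty$. The rank of $M(t)$ over $\F(t)$ is $\dim\Lambda-\kappa-\dim\Lambda_\infty\leq\sigma$. By Lemma~\ref{lem:smith},
$$\rank\Phi(a)\geq n(\dim\Lambda-\kappa)-\mu d\sigma .$$
Thus $\dim U_i(\Lambda)\leq n\kappa+\mu d\sigma$, and $\Delta_i(\Lambda)\geq(n/2-\mu d)\sigma\geq n\sigma/4$.

(b) The subspace $\Lambda_0\oplus\Lambda_\infty$ has codimension at most $\sigma$ in $\Lambda$, so its intersection with $\Lambda_1$ has dimension at least $\kappa-\sigma$. Write this intersection as $\{(z,z)\mid z\in Z\}$. For $z\in Z$, both $(z,0)$ and $(0,z)$ lie in $\Lambda$. Hence $Z\oplus Z$ is an $\iota_i$-invariant subspace of $\Lambda$, of codimension at most $\dim\Lambda-2(\kappa-\sigma)=3\sigma$.

(c) If $\sigma=0$, then $\Lambda=Z\oplus Z$ and $\dim Z=\kappa$. The kernel of $\Phi(t)$ projects injectively to the first summand $Z\otimes\F(t)$, and therefore onto it. So $\Theta(t)z\in Z\otimes\F(t)$ for each $z\in Z$. The coefficient of each power of $t$ in $\Theta(t)z$ then lies in $Z$. This says that $Z$ is invariant under $\Pi_{i,j}$ for all $j>0$. On $F\oplus F$ and for $j>0$, the projections $\Pi_{i,j}$ and $\Pi_{i,-j}$ send $(z,z')$ to $(\Pi_{i,j}z,0)$ and $(0,\Pi_{i,j}z')$. Both therefore preserve $\Lambda$.
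\end{proof}

\begin{lemma}\label{lem:zero}
If $\sigma_0(\Lambda)=\sigma_1(\Lambda)=0$, then $\Lambda$ is constant.
\end{lemma}

\begin{proof}
The group $\Gamma=\langle\iota_0,\iota_1\rangle$ is transitive on positions. We claim that the functions $\lambda_i\circ g$, for $i\in\{0,1\}$ and $g\in\Gamma$, separate positions. Suppose that they all agree at $p\neq p'$. Define
$$\theta(x)=\begin{cases}x+p'-p&\text{if $p'-p$ is even,}\\ p+p'-x&\text{if $p'-p$ is odd.}\end{cases}$$
Since $\iota_i(x)=x+(-1)^{x-i}$, the map $\theta$ commutes with $\iota_0$ and $\iota_1$. Thus $\theta(gp)=gp'$ for all $g\in\Gamma$, and $\lambda_i\circ\theta=\lambda_i$. In the first case this contradicts aperiodicity. In the second case, choose $x$ with $2x+1=p+p'$, and let $i\equiv x\bmod 2$. Then $\theta(x)=x+1$, so $j_x=\lambda_i(x)=\lambda_i(x+1)=-j_x$. This contradicts $j_x\neq0$, and the claim follows.

By the claim, the projection onto any single block is a product of projections of the form $g^{-1}\Pi_{i,j}\,g$. Lemma~\ref{lem:defect}(c) now shows that $\Lambda$ is the direct sum of its intersections with the blocks. These intersections are all the same subspace of $\F^s$, because $\Lambda$ is $\Gamma$-invariant.
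\end{proof}

\subsection{Counting subspaces}

\begin{lemma}\label{lem:count}
For $k\geq1$, at most $q^{22Ns^2k}$ subspaces $\Lambda\subseteq E_s$ satisfy $\sigma_0(\Lambda)+\sigma_1(\Lambda)=k$.
\end{lemma}

\begin{proof}
Let $L=\dim E_s=2Ns$, $h=3k$ and $R=\iota_0\iota_1$. By Lemma~\ref{lem:defect}(b), the subspace $\Lambda'=\Lambda\cap R^{-1}\Lambda$ has codimension at most $h$ in $\Lambda$. Let $P$ be a projection of $E_s$ onto a complement of $\Lambda'$ in $\Lambda$, with $P\Lambda'=0$, and put $R'=R(1-P)$. Then
$$R'\Lambda\subseteq\Lambda\qquad\text{and}\qquad\rank(R-R')\leq h.$$
There are at most $q^{2Lh}$ operators $R'$ with the second property. We bound the number of invariant subspaces of each.

The permutation $R$ has two cycles on positions, so $E_s$ is generated by $2s$ vectors as an $\F[R]$-module. Together with a basis of the image of $R-R'$, these vectors generate $E_s$ as an $\F[R']$-module, since the submodule that they generate is also $R$-invariant. Over a principal ideal domain, a submodule needs no more generators than the ambient module. Every $R'$-invariant subspace is therefore generated by $2s+h$ vectors, and there are at most $q^{L(2s+h)}$ of them. The total is at most $q^{L(2s+9k)}\leq q^{11Lsk}$.
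\end{proof}

\begin{proposition}\label{prop:sum}
Assume \eqref{eq:hyp} and $Ns^2\leq n/352$. Then
$$\sum_{\substack{\Lambda\subseteq E_s\\ \text{not constant}}}q^{-(\Delta_0(\Lambda)+\Delta_1(\Lambda))/2}\leq 2q^{-n/16}.$$
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:defect}(a), \ref{lem:zero} and \ref{lem:count}, the sum is at most
\[\sum_{k\geq1}q^{22Ns^2k-nk/8}\leq\sum_{k\geq1}q^{-nk/16}\leq2q^{-n/16}.\qedhere\]
\end{proof}

\section{Fixed Points of Words}\label{sec:words}

We now estimate the expected number of frames fixed by a word in $a$ and a random element $b$. The word may contain linearly many occurrences of $b$, and the admissible number does not depend on the size of the powers of $a$ between them.

\begin{theorem}\label{thm:words}
Let $a\in G$, let $1\leq N\leq n/(1500r^2)$, and let $j_1,\dots,j_{2N}$ satisfy \eqref{eq:hyp}. Let $b$ be a random element, and put
\begin{equation}\label{eq:word}
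w=a^{j_{2N}}\,(b^{-1}a^{j_{2N-1}}b)\cdots a^{j_2}\,(b^{-1}a^{j_1}b).
\end{equation}
Then $\EE_b\fix(w)\leq\omega+q^{-n/20}$.
\end{theorem}

\begin{proof}
Write $E=E_r$. Starting from a frame $x_1$ fixed by $w$, follow the trajectory
$$y_1=bx_1,\qquad y_2=a^{j_1}y_1,\qquad x_2=b^{-1}y_2,\qquad x_3=a^{j_2}x_2,\qquad\dots$$
This identifies the fixed frames with the pairs $(x,y)\in U_0(E)\times U_1(E)$ such that $y=bx$ and $x_1$ is a frame.

For such a pair, let $C\subseteq E$ be the smallest subspace with $x\in C\otimes V$. Then also $y\in C\otimes V$. Since $x_1$ is a frame, $C$ projects onto the block at position $1$. Call a subspace with this property \emph{admissible}. The only constant admissible subspace is $E$.

Fix a basis $c_1,\dots,c_m$ of each admissible $C$, taking the standard basis when $C=E$. It identifies $C\otimes V$ with $V^m$, and we use this identification to define $\gamma$ and $\beta_\xi$ on $C\otimes V$. Minimality of $C$ means that $x$ corresponds to an $m$-frame. As $m\leq2Nr\leq n/100$, we may apply \eqref{eq:prob} and obtain
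\begin{equation}\label{eq:sumC}
\EE_b\fix(w)\leq\frac1{1-q^{-n/3}}\sum_{C\text{ admissible}}W(C),
\end{equation}
where
$$W(C)=|\cF_m|\,q^{-mn}\,\#\{(x,y)\in U_0(C)\times U_1(C)\mid\gamma(x)=\gamma(y)\}.$$
We claim that $\sum_CW(C)\leq\omega+2q^{-n/16}$.

\medskip
\noindent{\sl Case 1: $V$ carries no form.}
Here $\omega=1$ and $W(C)=q^{-\Delta_0(C)-\Delta_1(C)}$. The term $C=E$ equals $1$. Since the $\Delta_i$ are nonnegative, Proposition~\ref{prop:sum} with $s=r$ bounds the remaining terms.

\medskip
\noindent{\sl Case 2: $V$ carries a form.}
Let $\rho_i(\xi)$ be the rank of $\beta_\xi$ on $U_i(C)$. Expanding the condition $\gamma(x)=\gamma(y)$ in the characters $\xi$ of $\cF_m$ and applying Lemma~\ref{lem:bias}, we get
\begin{equation}\label{eq:fourier}
W(C)\leq\sum_{\xi}\ \prod_{i=0,1}q^{\,\dim U_i(C)-mn/2-\rho_i(\xi)/2}.
\end{equation}
We encode each pair $(C,\xi)$ by a single subspace of $E\oplus E=E_{2r}$, following the usual description of a Lagrangian subspace by a subspace together with a form on it.

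Equip $E$ with the form $(z,z')=\sum_p(-1)^p\,z_p\cdot\bar z'_p$, and let $[\,,]$ be its tensor product with $\langle\,,\rangle$. This is a nondegenerate reflexive form on $E\otimes V$. Because $a$ is an isometry, the contributions of the positions $p$ and $\iota_ip$ cancel on $U_i(E)$. Since $U_i(E)$ has half the total dimension, it follows that
\begin{equation}\label{eq:perp}
U_i(E)^\perp=U_i(E)\qquad\text{and}\qquad U_i(C)^\perp=U_i(E)+C^\perp\otimes V.
\end{equation}
Let $\Xi$ be the matrix of $\xi$. Choose a linear map $Y\colon C\to E$ with $(Yc_k,c_l)=\Xi_{kl}$ for all $k$ and $l$. Then $[Yx,x']=\beta_\xi(x,x')$ for $x,x'\in C\otimes V$. Define
$$\Lambda=\Lambda(C,\xi)=\{(c,\,Yc+z)\mid c\in C,\ z\in C^\perp\}.$$
This subspace has dimension $L=\dim E$. It determines $C$, by projection to the first summand. It also determines $Y$ modulo $C^\perp$, hence $\Xi$, and hence $\xi$.

The space $U_i(\Lambda)$ consists of the pairs $(x,x')$ with
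$$x\in U_i(C)\qquad\text{and}\qquad x'\in U_i(E)\cap(Yx+C^\perp\otimes V).$$
By \eqref{eq:perp}, a suitable $x'$ exists if and only if $\beta_\xi(x,\cdot)$ vanishes on $U_i(C)$. Such $x$ form a space of dimension $\dim U_i(C)-\rho_i(\xi)$. For each of them, the possible $x'$ form a coset of
$$U_i(E)\cap(C^\perp\otimes V)=\big(U_i(E)+C\otimes V\big)^\perp,$$
which has dimension $nL/2-mn+\dim U_i(C)$. Adding the two dimensions gives
$$\Delta_i(\Lambda)=\tfrac{nL}2-\dim U_i(\Lambda)=mn-2\dim U_i(C)+\rho_i(\xi).$$
The term of \eqref{eq:fourier} indexed by $\xi$ is therefore exactly $q^{-(\Delta_0(\Lambda)+\Delta_1(\Lambda))/2}$.

We have $N(2r)^2\leq n/375$. So by Proposition~\ref{prop:sum} with $s=2r$, the pairs $(C,\xi)$ for which $\Lambda$ is not constant contribute at most $2q^{-n/16}$. Each remaining pair contributes $1$. If $\Lambda$ is constant, then so is $C$, and hence $C=E$. Then $\Lambda$ is the graph of $Y$, and $Y$ is block diagonal with equal blocks. Thus $\Xi$ is determined by its diagonal block at position $1$. That block is the matrix of a character of $\cF_r$, namely the restriction of $\xi$ to the forms that involve only the coordinates at position $1$. There are at most $|\cF_r|=\omega$ possibilities for it. This proves the claim.

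\medskip
Finally, $\omega\leq q^{r^2}\leq q^{n/1500}$ and $n\geq1500$. So \eqref{eq:sumC} and the claim give $\EE_b\fix(w)\leq\omega+4q^{-n/16}\leq\omega+q^{-n/20}$.
\end{proof}

\section{The Spectral Gap}

Let $\ell^2_0(X_r)$ be the space of functions on $X_r$ that sum to zero on every orbit. The eigenvalues of $T$ on this space are the nontrivial eigenvalues of the Schreier graphs. In this section we bound them, using the constants
$$J=q^{10^4r^3}\qquad\text{and}\qquad K=40J.$$

\subsection{Reduced words}
Theorem~\ref{thm:words} does not allow the exponent $0$, so we average over nonzero powers of $a$ only. Let $\nu$ be the law of $2(k-l)$, where $(k,l)$ is a uniformly chosen pair of distinct elements of $\{1,\dots,J\}$. This is a symmetric measure on the nonzero even integers in $[-2J,2J]$, and its atoms have mass at most $1/J$. Define self-adjoint operators on $\ell^2(X_r)$ by
$$A=\sum_j\nu(j)\,a^j\qquad\text{and}\qquad B=b^{-1}Ab.$$

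\begin{lemma}\label{lem:ihara}
If $T$ has norm greater than $1-K^{-2}$ on $\ell^2_0(X_r)$, then $AB$ has a real eigenvalue at least $1/4$ on $\ell^2_0(X_r)$.
\end{lemma}

\begin{proof}
All operators are restricted to $\ell_0^2(X_r)$. Let $f$ be a unit vector with $Tf=\pm(1-\delta)f$ and $\delta<K^{-2}$. Then $\|af\mp f\|^2+\|bf\mp f\|^2=4\delta$. Hence a word in $a$ and $b$ of even length $k$ moves $f$ by at most $2k\sqrt\delta$. The words in $A$ and $B$ have even length at most $2J+2$, so
$$\|Af-f\|,\ \|Bf-f\|\leq5J\sqrt\delta<\tfrac18 .$$

With $Q=\sum_{k=1}^Ja^{2k}$ we have $J(J-1)A=QQ^*-J$. Thus $A,B\geq-1/4$, and $1+zA$ and $1+zB$ are at least $1/2$ for $0\leq z\leq2$. On this interval, consider the continuous family of self-adjoint operators
$$H(z)=(1+zA)^{-1}+(1+zB)^{-1}-1 .$$
We have $H(0)=1$. On the other hand,
$$\big\|(1+2A)^{-1}f-\tfrac13f\big\|=\tfrac23\big\|(1+2A)^{-1}(f-Af)\big\|<\tfrac16,$$
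and the same holds for $B$. Therefore $\langle H(2)f,f\rangle<0$, and $H(z)$ is singular for some $z\in(0,2)$. Since
$$(1+zA)\,H(z)\,(1+zB)=1-z^2AB,$$
the number $z^{-2}$ is an eigenvalue of $AB$.
\end{proof}

Let $\ell\geq2$, and let $k_1,\dots,k_{2\ell},k'_1,\dots,k'_{2\ell}$ be independent with law $\nu$. In the free group on $a$ and $b$, put $c=b^{-1}ab$ and
$$v=a^{k_1}c^{k_2}\cdots a^{k_{2\ell-1}}c^{k_{2\ell}},\qquad v'=a^{k'_1}c^{k'_2}\cdots a^{k'_{2\ell-1}}c^{k'_{2\ell}}.$$
Call the pair $(v,v')$ \emph{good} if $vv'^{-1}$ is conjugate to a word \eqref{eq:word} in which $1\leq N\leq2\ell$, the sequence $(j_p)$ is aperiodic, and $0<|j_p|\leq4J$ for all $p$.

\begin{lemma}\label{lem:good}
The pair $(v,v')$ is good with probability at least $1-10\ell^3J^{-\lfloor\ell/2\rfloor}$.
\end{lemma}

\begin{proof}
Outside an event of probability at most $2J^{-\lfloor\ell/2\rfloor}$, the sequences $(k_p)$ and $(k'_p)$ differ both among their first $\lfloor\ell/2\rfloor$ terms and among their last $\lfloor\ell/2\rfloor$ terms. Let $\alpha$ and $\alpha+N$ be the first and last indices at which they differ, so that $\ell<N<2\ell$. Cancelling the common ends, we find that $vv'^{-1}$ is conjugate to a cyclic word that alternates between powers of $a$ and powers of $c$. Its $2N$ exponents are
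$$k_\alpha-k'_\alpha,\quad k_{\alpha+1},\dots,k_{\alpha+N-1},\quad k_{\alpha+N}-k'_{\alpha+N},\quad -k'_{\alpha+N-1},\dots,-k'_{\alpha+1}.$$
They are nonzero and at most $4J$ in absolute value.

If this sequence is not aperiodic, then it has a period $2P$ that divides $2N$ and is at most $N$. Fix $\alpha$, $N$ and $P$, for which there are at most $(2\ell)^3$ choices. The $2N-2$ entries in the displayed list that are not differences are then independent, with atoms of mass at most $1/J$. They are constant on each of the $2P$ residue classes with probability at most
$$J^{-(2N-2-2P)}\leq J^{-(N-2)}\leq J^{-\lfloor\ell/2\rfloor}.$$
A union bound completes the proof.
\end{proof}

\subsection{Expansion}

\begin{theorem}\label{thm:main}
Let $a\in G$ satisfy $\mu(a)\leq n/K$, and let $b$ be a random element. With probability at least $1-q^{-n/25}$, the operator $T$ has norm at most $1-K^{-2}$ on $\ell_0^2(X_r)$.
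\end{theorem}

\begin{proof}
The hypothesis implies $n\geq K>2^{10^4r^3}$, which justifies the numerical estimates below. Take $\ell=\lfloor n/(3000r^2)\rfloor$. Let $Z$ be the squared Hilbert--Schmidt norm of $(AB)^\ell$ on $\ell_0^2(X_r)$. The operator $(AB)^\ell$ is the average of $v$, and it acts as the identity on the $\omega$-dimensional space of functions that are constant on orbits. Hence
$$Z=\EE_{v,v'}\fix(vv'^{-1})-\omega .$$

If $(v,v')$ is good, then Theorem~\ref{thm:words} applies with $d=4J$, because $\mu d\leq n/10$ and $2\ell\leq n/(1500r^2)$. For the other pairs we use the bound $\fix\leq q^{rn}$. Since $\lfloor\ell/2\rfloor\geq n/(8000r^2)$, we have $J^{-\lfloor\ell/2\rfloor}\leq q^{-5rn/4}$. Lemma~\ref{lem:good} now gives
$$\EE_bZ\leq q^{-n/20}+10\ell^3q^{-rn/4}\leq2q^{-n/20}.$$
If the conclusion of the theorem fails, then $Z\geq16^{-\ell}$ by Lemma~\ref{lem:ihara}. By Markov's inequality, this has probability at most
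\[2\cdot16^\ell q^{-n/20}\leq2q^{n/750-n/20}\leq q^{-n/25}.\qedhere\]
\end{proof}

A random element almost always satisfies the hypothesis on $a$. The first moment calculation is given in Appendix~\ref{app}.

\begin{lemma}\label{lem:mu}
If $n\geq100K^2$ and $a$ is a random element, then $\mu(a)\leq n/K$ with probability at least $1-8q^{-n/(2K)}$.
\end{lemma}

\begin{corollary}\label{cor:main}
Let $G_0\leq G_1\leq G$ and $n\geq100K^2$. Let $a$ and $b$ be independent uniformly distributed elements of $G_1$. With probability at least $1-9q^{-n/(2K)}$, the following holds for every orbit of $G_1$ on $V^r$ and for every orbit of $G_1$ on subspaces of dimension at most $r$. The Schreier graph generated by $a$ and $b$ is connected, and all its nontrivial normalized eigenvalues have absolute value at most $1-K^{-2}$.
\end{corollary}

\begin{proof}
Condition on the cosets of $G_0$ that contain $a$ and $b$, and apply Lemma~\ref{lem:mu} and Theorem~\ref{thm:main}. This gives the statement for the orbits on $X_r$. The stabilizer of any $r$-tuple of vectors, or of any subspace of dimension at most $r$, contains the stabilizer of an $r$-frame. So each of the other orbits is an equivariant quotient of an orbit on $X_r$, and its nontrivial eigenfunctions lift to $\ell_0^2(X_r)$.
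\end{proof}

The same conclusion holds for any number $k\geq2$ of random generators, with $1-2/(kK^2)$ in place of $1-K^{-2}$, since the remaining generators act by contractions.

\begin{remark}
Some restriction on the eigenspaces of $a$ is necessary in Theorem~\ref{thm:main}. Suppose that $m\cdot\rank(a-1)<n$. Then for every $b$ there is a nonzero vector $u$ such that $a$ fixes $u,bu,\dots,b^{m-1}u$. Either these vectors form a union of connected components, or they form a path on $m$ vertices with at most two edges leaving it. So the gap tends to $0$ if $\rank(a-1)=o(n)$.
\end{remark}

\appendix
\section{Two counting arguments}\label{app}

\subsection{Proof of Lemma~\ref{lem:frames}}
In case (L), the group $SL(V)$ is transitive on $m$-frames, and their number is $\prod_{k<m}(q^n-q^k)\geq(1-q^{m-n})q^{mn}$.

In the other cases, Witt's theorem states that every isometry between subspaces of $V$ extends to an element of $G$ \cite[Theorem 7.4]{Taylor}. So $G$ is transitive on the frames with $\gamma(u)=f$. Such a frame lies in a nondegenerate subspace of dimension at most $2m$. The isometry group of the orthogonal complement fixes the frame. It also meets every coset of $G_0$, since it realizes all possible values of the determinant, spinor norm and Dickson invariant. Hence $G_0$ is transitive as well.

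To count the frames, choose $u_1,\dots,u_m$ in turn. Given independent $u_1,\dots,u_{k-1}$, the prescribed values of $\langle u_k,u_l\rangle$ for $l<k$ confine $u_k$ to a coset of a subspace of codimension $k-1$. On that subspace $\langle\,,\rangle$ has rank at least $n-2m$. Expand the condition on $\gamma(u_k)\in\cF_1$ in characters. By Lemma~\ref{lem:bias}, it is satisfied by at least
$$q^{n-k+1}|\cF_1|^{-1}\big(1-q^{m+1-n/2}\big)$$
vectors of the coset. Discarding the span of $u_1,\dots,u_{k-1}$ leaves at least
$$q^{n-k+1}|\cF_1|^{-1}\big(1-2q^{m+1-n/2}\big)$$
choices. The product over $k$ gives the stated bound, because $2mq^{m+1-n/2}\leq q^{2m+1-n/2}\leq q^{-n/3}$. \qed

\subsection{Proof of Lemma~\ref{lem:mu}}
Put $h=n/K\geq100K$. If $\mu(a)>h$, then there is a monic irreducible polynomial $f$, of some degree $e$, with $\dim\ker f(a)>he$. This forces $e<K$. Each nonzero $u\in\ker f(a)$ gives an $e$-frame $(u,au,\dots,a^{e-1}u)$ on which $a$ acts by the companion matrix of $f$. So there are at least $q^{he}/2$ frames with this property.

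For fixed $f$, the expected number of such frames is at most $2|\cF_e|\leq2q^{e^2}$, by \eqref{eq:prob}. There are at most $q^e$ choices of $f$ in degree $e$. By Markov's inequality,
\[\PP\big(\mu(a)>h\big)\leq\sum_{1\leq e<K}4q^{e(e+1-h)}\leq\sum_{e\geq1}4q^{-eh/2}\leq8q^{-h/2}.\]
This is the required bound. \qed

\end{document}
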